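# Beyond Mahler's inequality: sharp volume products in $L_p$ and dimension-free comparison of symplectic capacities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\ell_p^n$ minimizes the volume product among all $n$-dimensional subspaces of $L_p$. The symmetric Mahler inequality is the limit $p\to\infty$. The same argument proves the symmetric Funk volume conjecture of Faifman, Vernicos and Walsh. We then prove that all normalized symplectic capacities agree within a factor $8$ on centrally symmetric convex bodies, in every dimension. For arbitrary convex bodies, the cylindrical capacity, the Ekeland–Hofer–Zehnder capacity and the stabilized Gromov width agree within universal constants.

## 1. Introduction

We write $|K|$ for volume, $K^\circ$ for the polar body, $h_K$ for the support function, and $V^*$ for the Legendre transform. The width of $K$ in direction $u$ is $w_K(u)=h_K(u)+h_K(-u)$.

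### 1.1 Inverse Santaló inequalities

Fradelizi, Gozlan and Zugmeyer [FGZ] gave transport proofs of the inequality $\int e^{-V}\int e^{-V^*}\ge4^n$ for even convex $V$, when $n=1$ or $V$ is unconditional. This is the functional form of Mahler's conjecture $|K||K^\circ|\ge4^n/n!$ for symmetric bodies. The symmetric and general Mahler conjectures have since been resolved in preprints of OpenAI [O1, O2].

Every finite-dimensional normed space is a subspace of $L_\infty$. So the symmetric conjecture is one endpoint of a wider problem: minimize the volume product among subspaces of $L_p$. The other endpoint, $p=1$, is Reisner's theorem on zonoids [Re]. To my knowledge, no case $1<p<\infty$, $p\ne2$, was known. We settle all of them.

**Theorem 1.** Let $1<p<\infty$, $1/p+1/q=1$ and $0\le\lambda<1$. Suppose $(\mathbb R^n,\|\cdot\|)$ embeds isometrically in $L_p$, and put $V=\|\cdot\|^p/p$. Then
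$$
\mathcal I_\lambda(V):=\iint e^{-V(x)-V^*(\xi)+\lambda x\cdot\xi}\,dx\,d\xi\ \ge\ \kappa^n,
\qquad
\kappa:=\iint_{\mathbb R^2}e^{-\frac{|x|^p}{p}-\frac{|\eta|^q}{q}+\lambda x\eta}\,dx\,d\eta .
$$
For $\lambda=0$ this says that the unit ball $B$ satisfies
$$|B||B^\circ|\ge|B_p^n||B_q^n|.\tag{1}$$
If $p\ne2$, equality holds in (1) if and only if the space is isometric to $\ell_p^n$.

**Corollary 2.** For every origin-symmetric convex body $K\subset\mathbb R^n$ and $0<\lambda<1$,
$$\int_{\lambda K}|(K-x)^\circ|\,dx\ \ge\ \frac{2^n}{n!}\Big(\log\frac{1+\lambda}{1-\lambda}\Big)^n .$$

This is the symmetric part of [FVW, Conjecture 1.1]: Hanner polytopes minimize the Holmes–Thompson volume of Funk balls of every radius. It was proved in [FVW] for unconditional bodies. The limit $\lambda\to0$ is Mahler's inequality. The limit $\lambda\to1$ is Kalai's flag inequality, recently deduced from Mahler's by Winter [Wi].

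### 1.2 Symplectic capacities

The Gromov width $c_G$ of a domain is the supremum of $\pi r^2$ over symplectically embedded balls of radius $r$. The cylindrical capacity $c_Z$ is the infimum of $\pi r^2$ over symplectic embeddings of the domain into $B^2(r)\times\mathbb R^{2n-2}$. Capacities of convex bodies refer to their interiors. Every normalized capacity lies between $c_G$ and $c_Z$, including the Ekeland–Hofer–Zehnder capacity $c_{EHZ}$.

The strong Viterbo conjecture asserted that $c_G=c_Z$ on convex bodies. It implies the symmetric Mahler conjecture [AKO], but Haim-Kislev and Ostrover disproved it [HO]. Its dimension-free version survives ([He, Problem 1.4], [CHLS, Problem 8], [GO, Question 1.3]):

> Is there a universal constant $A$ such that $c_Z(X)\le A\,c_G(X)$ for every convex body $X\subset\mathbb R^{2n}$?

The best results I know of are the following.

- John's theorem gives the factor $4n^2$ in general and $2n$ for symmetric bodies [Vi].
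- Gluskin and Ostrover proved $c_Z\le4c_{EHZ}$ for symmetric bodies [GO].
- For symmetric $K$, one has $c_G(K\times K^\circ)=4$ [O3, Theorem 1.1].

**Theorem 3.** Let $X\subset\mathbb R^{2n}$ be a convex body.

(a) If $X$ is centrally symmetric, then $c_Z(X)\le8\,c_G(X)$.

(b) In general, $c_Z(X)\le28\,c_{EHZ}(X)$.

(c) In general, $c_{EHZ}(X)\le4\,c_G(X\times\mathbb R^{2n})$.

Part (a) answers the question for symmetric bodies. Since $c_Z(X\times\mathbb R^{2n})\le c_Z(X)$, parts (b) and (c) answer it for all convex bodies after stabilization. I do not prove the unstabilized bound $c_{EHZ}\le A\,c_G$ for general non-symmetric bodies. By (b), this is all that remains of the question.

For Lagrangian products, symmetry of one factor suffices.

**Theorem 4.** Let $K,T\subset\mathbb R^n$ be convex bodies with $T=-T$, and let $w=\min_{y\in\partial T}w_K(y)$. Then
$$w\le c_G(K\times T)\le c_Z(K\times T)\le2w .$$

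**Corollary 5.** The Gromov width of a closed symplectic toric manifold is at least half the lattice width of its moment polytope. No constant larger than $1/2$ works in all dimensions.

Here the torus is $\mathbb R^n/\mathbb Z^n$. The earlier lower bounds [AHN, AI] lose a factor that grows with $n$.

**Dependence on earlier work.** From [O1, O3] I take the idea of complexifying the linear forms that define a body and composing them with a conformal map of Gross's type [Gr]. Karasev's symplectic reductions [Ka] also motivated Section 2, where the new ingredient is an exact monotonicity formula. Theorem 1, Corollary 2 and Theorem 3(b) use no result of [O1–O3]. Theorem 3(a) uses the equality $c_G(K\times K^\circ)=4$. The remaining results use the lemma from [O3] stated in Section 5.

## 2. The sharp inequality in $L_p$

### 2.1 A starlike function

Put $E(x,\eta)=|x|^p/p+|\eta|^q/q-\lambda x\eta$. By Young's inequality, $E>0$ off the origin. Also $E(a^{1/p}x,a^{1/q}\eta)=aE(x,\eta)$, so $\{E\le1\}$ has area $\kappa$.

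Set $\sigma=\kappa/2\pi$. Parametrize the $C^1$ Jordan curve $\{E=1\}$ by $(U(\theta),W(\theta))$, with $U'=-\sigma E_\eta$ and $W'=\sigma E_x$. Euler's identity gives $UW'/p-U'W/q=\sigma$. Hence
$$x=a^{1/p}U(\theta),\quad \eta=a^{1/q}W(\theta)\quad\Longrightarrow\quad dx\wedge d\eta=\sigma\,da\wedge d\theta .\tag{2}$$
The period is therefore $2\pi$, and $U(\theta+\pi)=-U(\theta)$ because $E$ is even. With $W_*=\operatorname{sgn}(W)|W|^{q-1}$ we have $U'=-\sigma(W_*-\lambda U)$, which is Hölder continuous.

Let $F$ be the holomorphic function on the unit disc $\mathbb D$ with $F(0)=0$ and boundary values $U+i\widetilde U$, where $\widetilde U$ is the conjugate function. It is odd. By Privalov's theorem it is $C^1$ on $\overline{\mathbb D}$.

**Lemma 6.** On $\overline{\mathbb D}$, the function $F(w)/w$ has no zeros and $\operatorname{Re}(wF'/F)>0$.

*Proof.* The homeomorphism $(x,\eta)\mapsto(x,\operatorname{sgn}(\eta)|\eta|^{q-1})$ turns the orbits of the above dilations into rays. So the curve $(U,W_*)$ crosses each ray once, counterclockwise, and makes a half-turn in time $\pi$. Thus, for $0<t<\pi$,
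$$U(\theta)U'(\theta-t)-U'(\theta)U(\theta-t)=\sigma\big[U(\theta-t)W_*(\theta)-U(\theta)W_*(\theta-t)\big]>0 .$$

For a $\pi$-antiperiodic function, conjugation is given by
$$\widetilde U(\theta)=\frac1\pi\lim_{\varepsilon\to0}\int_\varepsilon^{\pi-\varepsilon}\frac{U(\theta-t)}{\sin t}\,dt .$$
Applying this to $U$ and $U'$, we get on the unit circle
$$\operatorname{Re}(\overline F\,wF')=U\widetilde U'-U'\widetilde U=\frac1\pi\int_0^\pi\frac{U(\theta)U'(\theta-t)-U'(\theta)U(\theta-t)}{\sin t}\,dt>0 .$$
So $F(e^{i\theta})$ never vanishes and its argument increases strictly. Its real part vanishes exactly twice, so its winding number is one. Hence the only zero of $F$ is a simple zero at $0$. The minimum principle, applied to $\operatorname{Re}(wF'/F)$, finishes the proof. ∎

Put $F_r(w)=F(rw)/r$ for $0<r\le1$, and $F_0(w)=F'(0)w$. By Lemma 6, for each $r\in[0,1]$ the formula
$$\zeta=a^{1/p}F_r(e^{i\theta})$$
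defines $C^1$ coordinates $(a,\theta)$ on $\mathbb C\setminus\{0\}$. Define
$$a_r(\zeta)=a,\qquad v_r(\zeta)=a^{1/p}e^{i\theta}F_r'(e^{i\theta}),\qquad m_r(\zeta)=\frac{p\,a}{\operatorname{Re}(\overline{v_r}\,\zeta)}>0,$$
and give all three the value $0$ at $\zeta=0$. They are positively homogeneous of degrees $p$, $1$ and $p-2$, and $v_r$ is odd. From $d\zeta=\zeta\,da/(pa)+iv_r\,d\theta$ we obtain
$$da=m_r\operatorname{Re}(\overline{v_r}\,d\zeta),\qquad da\wedge d\theta=m_r\,d(\operatorname{Re}\zeta)\wedge d(\operatorname{Im}\zeta).\tag{3}$$

### 2.2 The monotonicity formula

Let $b_1,\dots,b_N$ be nonzero vectors spanning $\mathbb R^n$. For $z\in\mathbb C^n$ put $z_j=b_j\cdot z$, and let $a_j,v_j,m_j$ be the values of $a_r,v_r,m_r$ at $z_j$. Set $H=\sum_ja_j$ and
$$Z(r)=\int_{\mathbb C^n}e^{-H}\det\Big(\sum_jm_jb_jb_j^T\Big)\,dz,$$
where $dz$ is Lebesgue measure.

For an index set $S$ of size $n+1$ and $u\in\mathbb C^N$, let $\Delta_S(u)$ be the determinant with columns $(u_j,b_j)$, $j\in S$. Then
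$$\Delta_S(u)=\sum_{j\in S}\delta_ju_j,\qquad \delta_j=\pm\det(b_i)_{i\in S\setminus\{j\}},\qquad \sum_{j\in S}\delta_jb_j=0 .$$
In particular, $\Delta_S$ vanishes at the vector $(z_j)_j$.

**Proposition 7.**
$$Z(1)=(2\pi)^n+\int_0^1\frac{dr}{r}\sum_{|S|=n+1}\int_{\mathbb C^n}e^{-H}\,|\Delta_S(v)|^2\prod_{j\in S}m_j\;dz .$$

*Proof.* If $(b_j)_{j\in I}$ is a basis, the map $z\mapsto(z_j)_{j\in I}$ has real Jacobian $\det(b_j)_{j\in I}^2$. So Cauchy–Binet and (3) give
$$Z(r)=\sum_{I\text{ basis}}\ \int_{(\mathbb R_+\times S^1)^I}e^{-H}\prod_{j\in I}da_j\,d\theta_j .\tag{4}$$
Since $H\ge\sum_{j\in I}a_j$, dominated convergence shows that $Z$ is continuous on $[0,1]$.

Let the planar coordinate systems vary with a parameter, so that the point with fixed coordinates $(a_j,\theta_j)$ moves with velocity $u_j$. We need two such variations:

- For the derivative $r\partial_r$, we have $u_j=v_j-z_j$.
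- Replacing $b_N$ by $e^\tau b_N$ has, at $\tau=0$, the same effect on (4) as taking $u_N=-z_N$ and all other $u_j=0$.

Consider the term $I$ of (4), with its integration variables fixed. Then $\dot z_j=u_j$ for $j\in I$. For $k\notin I$ and $S=I\cup\{k\}$, the relation $\sum_{j\in S}\delta_j\dot z_j=0$ gives $u_k-\dot z_k=\Delta_S(u)/\delta_k$. By (3),
$$-\dot a_k=m_k\operatorname{Re}\big(\overline{v_k}(u_k-\dot z_k)\big)=\frac{m_k}{\delta_k}\operatorname{Re}\big(\overline{v_k}\,\Delta_S(u)\big).$$

As $p>1$, the function $a_r(\zeta)$ is $C^1$ on $(0,1)\times\mathbb C$, and $a_0$ is $C^1$ on $\mathbb C$. Homogeneity gives $|\dot H|\le C\sum_{j\in I}a_j$, locally uniformly in the parameter. So we may differentiate under the integral.

Now substitute back $\prod_Ida_jd\theta_j=\delta_k^2\prod_Im_j\,dz$, and group the pairs $(I,k)$ according to $S$. Indices with $\delta_k=0$ contribute nothing, and we obtain
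$$\dot Z=\sum_{|S|=n+1}\int e^{-H}\operatorname{Re}\big(\overline{\Delta_S(v)}\,\Delta_S(u)\big)\prod_{j\in S}m_j\,dz .\tag{5}$$
For the first variation $\Delta_S(u)=\Delta_S(v)$. This gives the stated formula for $Z(1)-Z(0)$.

At $r=0$ we have $v_j=z_j$, so $\Delta_S(v)=0$. By (5), $Z(0)$ is unchanged when $b_N$ is rescaled. If $N>n$, order the vectors so that $b_1,\dots,b_{N-1}$ span, and rescale $b_N$ to $0$ in (4).

The terms with $N\in I$ tend to zero, because $|z|\to\infty$ and hence $H\to\infty$ pointwise. The other terms tend to those for $b_1,\dots,b_{N-1}$. So we may delete vectors until $N=n$, and then (4) gives $Z(0)=(2\pi)^n$. ∎

### 2.3 Proof of Theorem 1

**Finite sums.** Suppose first that $V(x)=\sum_j|b_j\cdot x|^p/p$. Take $r=1$ and define $\eta(\zeta)=a^{1/q}W(\theta)$. Then $E(\operatorname{Re}\zeta,\eta(\zeta))=a_1(\zeta)$. By (2) and (3), the derivative of $\eta$ with respect to $\operatorname{Im}\zeta$ is $\sigma m_1(\zeta)$.

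For $z=x+iy$ put
$$\xi(x,y)=\sum_j\eta(z_j)\,b_j .$$
If all $b_j\cdot x\ne0$, the map $y\mapsto\xi(x,y)$ is $C^1$. Its derivative $\sigma\sum_jm_jb_jb_j^T$ is positive definite, so the map is injective.

Young's inequality gives $V^*(\xi)\le\sum_j|\eta(z_j)|^q/q$. Therefore $V(x)+V^*(\xi)-\lambda x\cdot\xi\le H$. Changing variables, we get
$$\mathcal I_\lambda(V)\ge\sigma^nZ(1)\ge(2\pi\sigma)^n=\kappa^n .$$

**General subspaces.** In general $V(x)=\frac1p\int|b\cdot x|^p\,d\mu(b)$, for a finite measure $\mu$ on $S^{n-1}$ whose support spans. We claim that
$$\mathcal I_\lambda(V)\ge\kappa^n+\frac{\sigma^n}{(n+1)!}\int_0^1\frac{dr}r\int_{\mathbb C^n}e^{-\int a_r(b\cdot z)\,d\mu(b)}\Big(\int G_{r,z}\,d\mu^{\otimes(n+1)}\Big)dz,\tag{6}$$
where
$$G_{r,z}(b_0,\dots,b_n)=\Big|\det\big(v_r(b_j\cdot z),\,b_j\big)_{j=0}^n\Big|^2\prod_{j=0}^nm_r(b_j\cdot z).$$

For finitely supported $\mu$, multiply each atom by the $p$-th root of its mass. By homogeneity, (6) then follows from Proposition 7 and the bound $\mathcal I_\lambda(V)\ge\sigma^nZ(1)$.

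For general $\mu$, approximate weakly by finitely supported measures. The norms converge uniformly on the sphere, so the left side converges. The function $G_{r,z}$ is nonnegative and lower semicontinuous, so Fatou's lemma gives (6).

For $\lambda=0$, the integral $\mathcal I_0(V)$ equals $|B||B^\circ|$ times a constant depending only on $n$ and $p$. For $\ell_p^n$ it equals $\kappa^n$. This proves (1).

**Equality.** Suppose equality holds in (1). If $\mu$ is supported on $n$ lines, the space is $\ell_p^n$. Otherwise its support contains pairwise non-parallel vectors $b_0,\dots,b_n$ that span. Their linear relation $\sum\delta_jb_j=0$ has at least three nonzero coefficients.

By (6) and lower semicontinuity, $G_{r,z}(b_0,\dots,b_n)=0$ for almost all $(r,z)$. By continuity the determinant vanishes for all $(r,z)$. Take $r=1$ and write $v=v_1$. Since $v$ is odd and homogeneous,
$$\sum_jv(\delta_jz_j)=0\quad\text{whenever}\quad\sum_j\delta_jz_j=0 .$$
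Thus $v$ is additive, and hence real-linear. So $wF'=\alpha F+\alpha'\overline F$ on the circle, for some constants $\alpha,\alpha'$.

Comparing Fourier coefficients gives $\alpha'=0$ and $F=F'(0)w$. Hence $U$ is a sinusoid. The identity $|U|^p/p+|U'/\sigma|^p/q=1$ now forces $|\cos\theta|^p+|\sin\theta|^p\equiv1$, that is, $p=2$. ∎

### 2.4 Proof of Corollary 2

By approximation, assume $K=\{x:|b_j\cdot x|\le1,\ 1\le j\le N\}$. Apply Theorem 1 to $V_p=\sum_j|b_j\cdot x|^p/p$ and let $p\to\infty$. Then $V_p\to0$ on $K$, $V_p\to\infty$ off $K$, and $V_p^*\to h_K$.

The integrands are at most $e^{-(1-\lambda)(V_p+V_p^*)}$. Moreover $V_p(x)+V_p^*(\xi)\ge c(|x|+|\xi|)-1$, with $c>0$ independent of $p$. By dominated convergence,
$$\mathcal I_\lambda(V_p)\to\int_K\int e^{-h_{K-\lambda x}(\xi)}\,d\xi\,dx=\frac{n!}{\lambda^{n}}\int_{\lambda K}|(K-x)^\circ|\,dx .$$
The case $K=[-1,1]$ shows that $\kappa\to\frac2\lambda\log\frac{1+\lambda}{1-\lambda}$. ∎

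## 3. Balls in symmetric bodies

Write points of $\mathbb R^{2n}$ as $\gamma=(x,\xi)$. Put $J(x,\xi)=(-\xi,x)$ and $\omega(\gamma,\gamma')=J\gamma\cdot\gamma'$. Capacities of convex bodies are Hausdorff continuous, so we may approximate bodies freely.

For a convex body $X$ define
$$\beta=\max\{\omega(u,u'):\ w_X(u)\le1,\ w_X(u')\le1\}.$$
For a maximizing pair, the functions $u\cdot\gamma$ and $u'\cdot\gamma/\beta$ are conjugate linear symplectic coordinates. They map $X$ into a rectangle of area $1/\beta$. Hence, as in [GO],
$$c_Z(X)\le1/\beta .\tag{7}$$

**Proof of Theorem 3(a).** We show that a nonlinear shear places a polar product inside $X$. For $n=1$ all capacities equal the area, so let $n\ge2$.

Assume that $X=-X$ is smooth and strictly convex. Rescale so that $\max_{u,u'\in X^\circ}\omega(u,u')=1$. Then $\beta=1/4$, so $c_Z(X)\le4$. The body $Y=JX^\circ$ satisfies
$$Y\subset X=\{\gamma:\ \omega(\gamma_0,\gamma)\le1\text{ for all }\gamma_0\in Y\}.\tag{8}$$
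Let $K$ be the projection of $Y$ to the $x$-space. By (8), $\{0\}\times K^\circ\subset X$.

Let $\|\cdot\|$ be the norm with unit ball $Y$, and put $N=\frac12\|\cdot\|^2$. Define
$$f(x)=\tfrac12\min_{\xi}\big(x\cdot\xi+N(x,\xi)\big).$$
The minimizer is unique and depends continuously on $x$. So $f$ is $C^1$ and $2$-homogeneous. At the minimizing point $\gamma=(x,\xi)$ we have $N_\xi=-x$ and $\nabla f(x)=\frac12(\xi+N_x)$.

Put $\gamma'=J\nabla N(\gamma)=(x,N_x)$. Since $\nabla N(\gamma)\in\|\gamma\|Y^\circ$ and $Y^\circ=JX$,
$$(x,\nabla f(x))=\tfrac12(\gamma+\gamma'),\qquad \gamma,\gamma'\in\|\gamma\|X,\qquad\omega(\gamma,\gamma')=\|\gamma\|^2 .$$

Suppose $x\in K$, and choose $\gamma_0\in Y$ above $x$. Both $\gamma-\gamma_0$ and $\gamma'-\gamma$ lie in the Lagrangian subspace $\{0\}\times\mathbb R^n$. Using (8),
$$\|\gamma\|^2=\omega(\gamma,\gamma'-\gamma)=\omega(\gamma_0,\gamma'-\gamma)\le2\|\gamma\| .$$
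So $\|\gamma\|\le2$ and $(x,\nabla f(x))\in2X$.

By homogeneity, the shear $(x,\xi)\mapsto(x,\xi+\nabla f(x))$ maps $\frac14K\times\frac12K^\circ$ into $X$. Mollifying $f$ gives a smooth symplectomorphism that maps this product into $(1+\varepsilon)X$. Therefore
$$c_G(X)\ge\tfrac18\,c_G(K\times K^\circ)=\tfrac12\ge\tfrac18\,c_Z(X).\qquad∎$$

## 4. Cylinders around arbitrary convex bodies

For smooth $X$, the capacity $c_{EHZ}(X)$ is the least action of a closed characteristic on $\partial X$. For a Lipschitz path $\theta$ put
$$A(\theta)=\frac12\int\omega(\theta,\dot\theta),\qquad L_X(\theta)=\int h_X(\dot\theta).$$
Clarke's dual action principle (see [AO]) states that
$$\frac1{4c_{EHZ}(X)}=\sup_{\theta\text{ closed}}\frac{A(\theta)}{L_X(\theta)^2}.\tag{9}$$
By approximation, closed polygons suffice in the supremum.

We first prove a version of Theorem 3(b) with four spare dimensions. We then find those dimensions inside $\mathbb R^{2n}$. The first step draws on stable displacement [Po] and on the suspension of Hamiltonian flows [LM].

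**Lemma 8.** If $X'\subset\mathbb R^{2d}$ is a convex body and $B\subset\mathbb R^4$ is a ball, then $c_Z(X'\times B)\le8\,c_{EHZ}(X')$.

*Proof.* Assume $X'$ is smooth and strictly convex. Let $\gamma_0$ be a closed characteristic of action $c=c_{EHZ}(X')$. Place the origin at the midpoint of two distinct points of $\gamma_0$; this is an interior point of $X'$.

Parametrize by $\dot\gamma_0=J\nu$, where $\nu$ is the outer normal with $\nu\cdot\gamma_0=1$. The period is $2c$, and
$$\omega(\gamma_0,\dot\gamma_0)=1,\qquad\omega(\gamma,\dot\gamma_0)\le1\quad(\gamma\in X').$$

On $\mathbb R^{2d}\times\mathbb R^2$ consider the Hamiltonian $H(\gamma,q,p)=\omega(\gamma,\gamma_0(q))$. For $\gamma\in X'$, it is $2c$-periodic in $q$ with $\partial_qH\le1$. By the choice of origin it vanishes for some $q$. Hence $|H|\le2c$ when $\gamma\in X'$.

Its flow is
$$\phi_t(\gamma,q,p)=\Big(\gamma-t\gamma_0(q),\ q,\ p+\tfrac{t^2}2-t\,\omega(\gamma,\dot\gamma_0(q))\Big).$$
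Fix $T>2$ and $\varepsilon>0$ with $2\varepsilon<T^2/2-T$. Let $\Sigma=\mathbb R\times(-\varepsilon,\varepsilon)$ and $\mathcal U=\operatorname{int}X'\times\Sigma$. Starting in $\mathcal U$, the flow raises $p$ by at least $t^2/2-t$. So $\phi_t(\mathcal U)\cap\mathcal U=\emptyset$ for all $t\ge T$.

Define on $\mathcal U\times\Sigma$ the map
$$(u,t,s)\mapsto\big(\phi_t(u),\ t\bmod T,\ s-H(u)\big).$$
Before reduction modulo $T$, this is the time-one map of the Hamiltonian $tH(u)$, so it is symplectic. It is injective by the disjointness just proved. Its last two coordinates lie in an annulus of area $T(4c+2\varepsilon)$, which embeds symplectically in a disc of the same area.

Finally, a linear symplectic map sends $B$ into $\Sigma\times\Sigma$. Let $T\to2$ and $\varepsilon\to0$. ∎

**Lemma 9.** Let $\theta$ be a closed polygon in $\mathbb R^{2n}$ with $L_X(\theta)=1$. For every $m\ge1$ there is a closed polygon $\theta'$ with at most $m$ edges such that
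$$L_X(\theta')\le1,\qquad A(\theta)\le A(\theta')+4\beta\sqrt{n/m}.$$

*Proof.* Let $e_i$ be the edges of $\theta$, so that $\sum e_i=0$. For any index set $I$,
$$w_X\Big(\sum_{i\in I}e_i\Big)=h_X\Big(\sum_{i\in I}e_i\Big)+h_X\Big(\sum_{i\notin I}e_i\Big)\le1 .$$
Thus $w_X(\sum\pm e_i)\le2$ for all signs. The bilinear form $Q(s,t)=\sum s_it_j\,\omega(e_i,e_j)$ therefore satisfies $|Q(s,t)|\le4\beta\|s\|_\infty\|t\|_\infty$.

Grothendieck's theorem, in its factorization form [Pi], gives probability vectors $\mu',\mu''$ with
$$|Q(s,t)|\le4\beta K_G\,\|s\|_{L_2(\mu')}\|t\|_{L_2(\mu'')},\qquad K_G<2 .$$
By antisymmetry, the same holds with $\mu'$ and $\mu''$ exchanged. Taking the geometric mean of the two bounds, we may replace both vectors by their average. Mixing in a little of the uniform vector gives a strictly positive probability vector $\mu$ with
$$|Q(s,t)|\le8\beta\,\|s\|_{L_2(\mu)}\|t\|_{L_2(\mu)} .$$

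Parametrize $\theta$ on $[0,1]$, traversing $e_i$ at constant speed in time $\mu_i$. The kernel $k(s,t)=\omega(\dot\theta(s),\dot\theta(t))$ defines an operator on $L_2[0,1]$ of norm at most $8\beta$ and rank at most $2n$. Hence $\|k\|_{L_2([0,1]^2)}\le8\beta\sqrt{2n}$.

Let $\theta'$ have vertices $\theta(j/m)$. Subadditivity of $h_X$ gives $L_X(\theta')\le1$. We have $A(\theta)=\frac12\iint_{s<t}k$. The difference $A(\theta)-A(\theta')$ is the part of this integral in which $s$ and $t$ lie in the same interval $[j/m,(j+1)/m]$. That region has measure $1/(2m)$, and Cauchy–Schwarz gives the claim. ∎

**Proof of Theorem 3(b).** Let $\theta$ be a closed polygon with $L_X(\theta)=1$. By (9), it suffices to show that $A(\theta)\le7/c_Z(X)$.

If $n\le2$, take $m=1$ in Lemma 9. Then $A(\theta)\le6\beta$, and (7) applies.

If $n\ge3$, take $m=n-1$, so that $A(\theta)\le A(\theta')+5\beta$. The edges of $\theta'$ sum to zero, so they lie in a complex subspace $P\subset\mathbb C^n$ of complex dimension $n-2$. Let $X'$ be the orthogonal projection of $X$ to $P$. Then $h_{X'}=h_X$ on $P$, and $X\subset X'\times B$ for some ball $B\subset P^\perp$. By (9), Lemma 8 and (7),
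$$A(\theta)\le\frac1{4c_{EHZ}(X')}+5\beta\le\frac{2+5}{c_Z(X)}.\qquad∎$$

**Remark.** Unlike in the symmetric case, linear maps cannot prove (b). Put $N=2n+1$. The circulant matrix with zero diagonal and entries $\cot(\pi(k-j)/N)$ has eigenvalues $0$ and $i(N-2l)$, $1\le l<N$. So it equals $(\omega(e_j,e_k))$ for vectors $e_1,\dots,e_N$ that span $\mathbb R^{2n}$ and sum to zero.

For the simplex $X=\{\gamma:e_j\cdot\gamma\le1/N\}$ we have $w_X(\sum s_je_j)=\max s-\min s$. Hence $\beta\le N^2/4$. The polygon with edges $e_1,\dots,e_N$ has $L_X=1$ and $A\sim N^2\log N/(2\pi)$, so $c_{EHZ}(X)=O(1/(\beta\log N))$.

On the other hand, every planar convex body lies in a parallelogram of at most twice its area. So every linear symplectic cylinder containing $X$ has capacity at least $1/(2\beta)$.

## 5. Balls in products with one symmetric factor

We use the following result. Here $\omega_0$ is the standard form on complex space, and a ball of radius $r$ has capacity $\pi r^2$.

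**Holomorphic ball lemma** [O3, Theorem 2.1]. Let $\Omega\subset\mathbb C^n$ be open with $0\in\Omega$, and let $f:\Omega\to\mathbb C^N$ be holomorphic. Suppose that $f^{-1}(0)=\{0\}$, that $|f(z)|=O(|z|^k)$ at $0$ for an integer $k\ge1$, and that $\{|f|^2\le s\}$ is compact for every $s<1$. Then $\{|f|<1\}$, with the form $\omega_0+f^*\omega_0$, contains symplectic balls of every capacity below $\pi k$.

**Proposition 10.** If $K\subset\mathbb R^n$ is a convex body with $0\in\operatorname{int}K$, then
$$c_G\big(K\times(K^\circ\cap-K^\circ)\big)\ge2 .$$

*Proof.* We follow the scheme of [O3], replacing its symmetric planar domain by an unbounded one-sided domain.

**The domain.** Fix $0<\varepsilon<1/2$. For $t=u+iv$ with $|v|<\pi/2$, put
$$s=(1+\varepsilon)e^{-t/2},\qquad R=|s|,\qquad\zeta=s-\varepsilon,\qquad g(t)=\zeta^{-2}-1 .$$
Let $D$ be the set where $\operatorname{Re}\zeta>0$ and $\operatorname{Re}\zeta^2>1/2$. These two conditions imply $|\arg(\zeta+\varepsilon)|<\pi/4$. Hence $g:D\to\mathbb D$ is biholomorphic, and $g(0)=0$. On $D$ the coordinate $u$ is bounded above, and $|\zeta|\le R\le(1+\sqrt2\,\varepsilon)|\zeta|$.

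For fixed $v$, the quadratic
$$Q(R)=2\operatorname{Re}\zeta^2-1=2R^2\cos v-4\varepsilon R\cos(v/2)+2\varepsilon^2-1$$
has one positive root $R_0$. The horizontal slice of $D$ is the half-line $R>R_0$.

We have $(Q/R)'\ge2\cos v$ and $2R_0\cos v\ge4\varepsilon\cos(v/2)\ge2\varepsilon$. Also $1-|g|^2=Q/|\zeta|^4$ and $g'=s\zeta^{-3}$. Consequently, on $D$,
$$Q\ge\frac{2\varepsilon R(R-R_0)}{R_0},\qquad|g|^2\le e^{-Q/R^4},\qquad|g'|^2\le\frac{64}{R^{4}}.\tag{10}$$

**A slice estimate.** For $k\ge2$ define
$$A_k(u+iv)=k\int_{-\infty}^u\big(|g|^{2k-2}|g'|^2\big)(u'+iv)\,du' .$$
The integrand and its derivatives decay exponentially as $u'\to-\infty$, so $A_k$ is smooth. Put $M=(1+2\varepsilon)^2$. We claim that, uniformly on $D$ as $k\to\infty$,
$$0\le A_k\le M|g|^{2k}+o(1).\tag{11}$$

Fix a large $L$, and consider first the part of the integral where $R\ge L$. We use (10) and $|du|=2|dR|/R$. Below, $C$ denotes absolute constants.

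- On $R_0<R\le2R_0$ we have $Q/R^4\ge\varepsilon(R-R_0)/(4R_0^4)$. The contribution is at most $C/(\varepsilon R_0)$. This range meets $R\ge L$ only if $R_0\ge L/2$.
- On $R\ge2R_0$ we have $Q\ge2\varepsilon R$, so $k|g|^{2k-2}\le R^3/\varepsilon$. The contribution is at most $(C/\varepsilon)\int_L^\infty R^{-2}dR$.

So this part is at most $C/(\varepsilon L)$, uniformly in $k$ and $v$.

The remaining set $\overline D\cap\{R\le L\}$ is compact. On $\partial D$ we have $1-\zeta^2=\overline\zeta^{\,2}$, and therefore
$$\operatorname{Re}\frac g{g'}=\frac{|\zeta|^2}{R^2}\operatorname{Re}(\zeta s)=\frac{|\zeta|^2}{R^2}\Big(\frac12+\varepsilon\operatorname{Re}\zeta\Big)>\frac1{2M}.$$
By compactness there is $\rho<1$ such that $2M\operatorname{Re}(g/g')\ge1$ at all points of this set with $|g|\ge\rho$. Since
$$\partial_u|g|^{2k}=2k|g|^{2k-2}|g'|^2\operatorname{Re}(g/g'),$$
we get, on the whole compact set,
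$$k|g|^{2k-2}|g'|^2\le M\,\partial_u|g|^{2k}+O(k\rho^{2k-2}).$$
Integrate in $u$, let $k\to\infty$, and then let $L\to\infty$. This proves (11).

**The embedding.** We may assume that $K$ is a polytope with vertices $b_1,\dots,b_N$. Let
$$\Omega=\{z\in\mathbb C^n:\ b_j\cdot z\in D\text{ for all }j\},\qquad f_j(z)=g(b_j\cdot z)^k .$$
The hypotheses of the ball lemma hold. The set $\Omega$ is bounded, because $0\in\operatorname{int}K$. For $z=u+iv\in\Omega$ define
$$\Psi(z)=\Big(\frac uk+\sum_jA_k(b_j\cdot z)\,b_j,\ \ v\Big).$$
Since $\partial_uA_k=|(g^k)'|^2/k$, we have $\Psi^*\omega=(\omega_0+f^*\omega_0)/k$.

For fixed $v$, the admissible $u$ form an intersection of half-spaces. On this convex set, the first component of $\Psi$ has positive definite derivative. So $\Psi$ is an embedding.

By (11), $\Psi$ maps $\{|f|<1\}$ into
$$(M+o(1))K\times\tfrac\pi2(K^\circ\cap-K^\circ).$$
By the ball lemma, this product has Gromov width at least $\pi$. Let $k\to\infty$ and then $\varepsilon\to0$. ∎

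**Proof of Theorem 4.** Translate $K$ so that $0\in\operatorname{int}K$. On $K^\circ\cap-K^\circ$ we have $w_K\le2$. So $\frac w2(K^\circ\cap-K^\circ)\subset T$, and Proposition 10 gives $c_G(K\times T)\ge w$.

For the upper bound, choose $y\in\partial T$ with $w_K(y)=w$, and $b\in T^\circ$ with $b\cdot y=1$. The vectors $(y,0)$ and $(0,b)$ show that $\beta\ge1/(2w)$. Now apply (7). ∎

**Proof of Corollary 5.** Let $\Delta$ be the moment polytope, and let $\ell=\min_{y\in\mathbb Z^n\setminus\{0\}}w_\Delta(y)$ be its lattice width. The manifold contains $\operatorname{int}\Delta\times\mathbb R^n/\mathbb Z^n$. The interior of $T=\{w_\Delta\le\ell/2\}$ injects into the torus. So Theorem 4 gives $c_G\ge\ell/2$.

The simplex $\operatorname{conv}(e_1,\dots,e_n,-\sum e_i)$ has volume $(n+1)/n!$ and lattice width at least $2$. By toric resolution, it is a Hausdorff limit of Delzant polytopes. For the corresponding manifolds, the volume bound $c_G^n\le n!|\Delta|$ gives $\limsup c_G/\ell\le\frac12(n+1)^{1/n}$. This tends to $1/2$ as $n\to\infty$. ∎

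## 6. The stabilized Gromov width

**Proof of Theorem 3(c).** Assume $0\in\operatorname{int}X$. Put $c=c_{EHZ}(X)$, $r=c/4$ and $T=r(X^\circ\cap-X^\circ)$.

Cut any path $\theta$ in $T$ into arcs of $L_X$-length $2r$, the last possibly shorter. Close each arc by two segments through the origin. These segments contribute nothing to $A$, and each has length at most $r$. By (9), each arc has $A\le(4r)^2/(4c)=r$. Hence
$$A(\theta)\le\tfrac12L_X(\theta)+r .$$

It follows that the Mañé-type potential
$$f(y)=\inf\big\{\tfrac12L_X(\theta)-A(\theta):\ \theta\text{ a path in }T\text{ from }0\text{ to }y\big\}$$
is finite on $T$. Appending a segment gives
$$f(y+u)-f(y)\le\tfrac12h_X(u)-\tfrac12Jy\cdot u .$$
So $f$ is Lipschitz, and $\nabla f(y)+\frac12Jy\in\frac12X$ almost everywhere. After mollification with an even kernel, this holds for a smooth $f$ everywhere on $(1-\varepsilon)T$.

Consider the map
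$$(x,y)\mapsto\big(x+\nabla f(y)+\tfrac12Jy,\ \ x+\nabla f(y)-\tfrac12Jy\big).$$
It is a symplectic shear followed by a linear isomorphism that pulls $\omega\oplus(-\omega)$ back to $\sum dx_i\wedge dy_i$. It embeds $\frac12X\times(1-\varepsilon)T$ into $X\times(\mathbb R^{2n},-\omega)$. The second factor is symplectomorphic to $(\mathbb R^{2n},\omega)$.

Proposition 10, applied in dimension $2n$, now gives
$$c_G(X\times\mathbb R^{2n})\ge(1-\varepsilon)\,r=(1-\varepsilon)\,c/4 .$$
Let $\varepsilon\to0$. ∎

## References

- [AHN] G. Averkov, J. Hofscheier, B. Nill, *Generalized flatness constants, spanning lattice polytopes, and the Gromov width*, Manuscripta Math. 170 (2023).
- [AI] F. Ambro, A. Ito, *Successive minima of line bundles*, Adv. Math. 365 (2020).
- [AKO] S. Artstein-Avidan, R. Karasev, Y. Ostrover, *From symplectic measurements to the Mahler conjecture*, Duke Math. J. 163 (2014).
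- [AO] S. Artstein-Avidan, Y. Ostrover, *A Brunn–Minkowski inequality for symplectic capacities of convex domains*, IMRN (2008).
- [CHLS] K. Cieliebak, H. Hofer, J. Latschev, F. Schlenk, *Quantitative symplectic geometry*, MSRI Publ. 54 (2007).
- [FGZ] M. Fradelizi, N. Gozlan, S. Zugmeyer, *Transport proofs of some functional inverse Santaló inequalities*, arXiv preprint (2021).
- [FVW] D. Faifman, C. Vernicos, C. Walsh, *Volume growth of Funk geometry and the flags of polytopes*, arXiv:2306.09268.
- [GO] E. Gluskin, Y. Ostrover, *Asymptotic equivalence of symplectic capacities*, arXiv:1509.01797.
- [Gr] R. Gross, *A conformal Skorokhod embedding*, Electron. Commun. Probab. 24 (2019).
- [He] D. Hermann, *Non-equivalence of symplectic capacities for open sets with restricted contact type boundary*, Prépublication d'Orsay 32 (1998).
- [HO] P. Haim-Kislev, Y. Ostrover, *A counterexample to Viterbo's conjecture*, Ann. of Math. 203 (2026).
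- [Ka] R. Karasev, *Mahler's conjecture for some hyperplane sections*, Israel J. Math. 241 (2021).
- [LM] F. Lalonde, D. McDuff, *The geometry of symplectic energy*, Ann. of Math. 141 (1995).
- [O1] OpenAI, *The symmetric Mahler conjecture and its equality cases*, preprint (2026), github.com/openai/math.
- [O2] OpenAI, *The Mahler conjecture for general convex bodies*, preprint (2026), ibid.
- [O3] OpenAI, *Symplectic balls in symmetric polar products*, preprint (2026), ibid.
- [Pi] G. Pisier, *Grothendieck's theorem, past and present*, Bull. Amer. Math. Soc. 49 (2012).
- [Po] L. Polterovich, *An obstacle to non-Lagrangian intersections*, The Floer Memorial Volume, Birkhäuser (1995).
- [Re] S. Reisner, *Zonoids with minimal volume-product*, Math. Z. 192 (1986).
- [Vi] C. Viterbo, *Metric and isoperimetric problems in symplectic geometry*, J. Amer. Math. Soc. 13 (2000).
- [Wi] M. Winter, *A relation between Mahler volume and flag number for convex polytopes*, arXiv:2610.09990.
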